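\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sg}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[The three-soliton condition and genus three]{Hirota's three-soliton condition for arbitrary analytic symbols:\\ the theta function of genus three}
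\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bilinear equation $P(D)f\cdot f=0$ which passes Hirota's three-soliton test is expected to
have $N$-soliton solutions for all $N$. General theorems of this kind have so far been available
for polynomial $P$. We treat an arbitrary even holomorphic germ $P$, so that difference, delay
and integral equations are included. Suppose that $P$ is squarefree, has at least three essential
variables, and that its zero set near the origin is not a union of hyperplanes. We prove that the
three-soliton condition implies all $N$-soliton conditions, and we find all its solutions: up to a
Gaussian factor and a linear substitution, $P$ is a quadratic form, or an even theta function of
genus three with vanishing theta constant, or a limit of such theta functions. The KP, BKP,
two-dimensional Toda, Hirota and Miwa equations are thus degenerations of one nonlocal soliton
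equation, and in four or more variables only linearizable equations pass the test. We also prove
the implication, in any number of variables, for every irreducible differential--difference symbol,
with no restriction on the order, the stencil or the commensurability of the shifts.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{The three-soliton condition beyond polynomials}
Let $P$ be an even function with $P(0)=0$. The bilinear equation $P(D)f\cdot f=0$ always has
two-soliton solutions, and for each $N\ge3$ the existence of $N$-soliton solutions is a functional
equation for its symbol $P$, the $N$-soliton condition ($N$SC) \cite{Hirota1980,Hirota2004}. Two
questions have accompanied the method from its beginning. Which symbols satisfy the 3SC? Does the
3SC imply all the other conditions? Neither question is confined to polynomials. The symbols of the
Toda lattice, of the intermediate long wave equation and of the difference equations of Hirota
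\cite{Hirota1981} and Miwa \cite{Miwa1982} are transcendental, and the same test is applied to them.

For polynomials, Hietarinta \cite{Hietarinta1987} found the solutions of low degree by a computer
search, and Newell and Zeng \cite{NewellZeng1986} reduced the conditions to finitely many for certain
weighted homogeneous symbols. The equations of G\"urses and Pekcan \cite{GursesPekcan2025} show that
repeated factors can destroy the implication. Shi \cite{ShiI} proved this for the whole class
$L(D_x^3+\Lambda)^{2n+1}$, $n\ge1$, conjectured that the implication holds on every simple component
of the dispersion variety other than a hyperplane, and verified the conjecture for several families;
see also \cite{ShiII}. The strongest results known to us are those of \cite{ShiIII}. There the
implication is proved for irreducible polynomials and for plane polynomials without linear factors.
It is also shown that a simple component through the origin which carries the 3SC, is not a cone and
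involves at least three variables belongs to one of three polynomials of KP or BKP type.

These results depend on the degree of $P$ or on the behaviour of an algebraic variety at infinity.
For other symbols we know only of individual examples and of searches within a fixed ansatz, such as
that of Hietarinta and Zhang on a $3\times3$ stencil \cite{HietarintaZhang2013}.

\subsection{Theta symbols and the classification}
We answer both questions in three or more variables for symbols which are merely holomorphic near
the origin. The answer is governed by the theta function
\[
\theta_{a,b}(z,\tau)=\sum_{n\in\Z^3+a}\exp\bigl(\pi\ii\,n\cdot\tau n+2\pi\ii\,n\cdot(z+b)\bigr),\qquad z\in\C^3,
\]
where $(a,b)$ is an even half-integer characteristic and $\tau$ satisfies $\theta_{a,b}(0,\tau)=0$.
It enters as the \emph{symbol} of the equation, which therefore reads
\begin{equation}\label{eq:master}
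\sum_{n\in\Z^3+a}e^{\pi\ii\,n\cdot\tau n+2\pi\ii\,n\cdot b}\,f(t+2\pi\ii n)\,f(t-2\pi\ii n)=0 .
\end{equation}
The functions obtained from these theta functions by linear substitutions, Gaussian factors and
limits will be called \emph{theta symbols}. We prove the following.
\begin{enumerate}
\item \textbf{Hirota integrability of theta symbols (Theorem~\ref{thm:I}).} Every theta symbol
satisfies the $N$SC on its whole zero set for every $N$. In particular \eqref{eq:master} has
$N$-soliton solutions for all $N$.
\item \textbf{Classification in three or more variables (Theorem~\ref{thm:II}).} Let $P$ be a
squarefree germ with at least three essential variables whose zero set is not a union of hyperplanes.
If $P$ satisfies the 3SC, then it is equivalent to a quadratic form or to a theta symbol. Hence it is
an entire function and satisfies all $N$SC. The theta symbols which occur form two families: one is
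indexed by the curves $y^2=f_8(x)$, singular ones included, and the other consists of the products of
a sigma function of genus two with one of genus one. In four or more essential variables only the
quadratic forms remain, and their equations are linear in $\log f$.
\item \textbf{Differential--difference equations (Theorem~\ref{thm:III}).} For an irreducible
exponential polynomial $P=\sum_jP_j(z)e^{\lambda_j(z)}$ in any number of variables, two included, the
3SC implies all $N$SC.
\end{enumerate}

No growth, periodicity or algebraicity is assumed in (2). These properties come out of a geometric
consequence of the 3SC. When three momenta collide, the condition says that the dispersion surface is
a \emph{minimal surface} for the metric given by the quadratic part of $P$. This equation determines
the surface from the Taylor polynomial of degree four of $P$, and the theta divisors of hyperelliptic
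curves of genus three supply one solution for each general choice of that polynomial.

General analytic symbols in two variables are not covered, and we do not prove the componentwise
conjecture of \cite{ShiI} in full; see Section~\ref{sec:discussion}.

\subsection{Organization}
Section~\ref{sec:prelim} contains the definitions, and Section~\ref{sec:I} the proof of
Theorem~\ref{thm:I}. In Section~\ref{sec:collisions} we extract two differential identities from the
3SC. They are solved in Section~\ref{sec:rank3} when the quadratic part of $P$ has rank at least
three and in Section~\ref{sec:rank2} when it has smaller rank; this proves Theorem~\ref{thm:II}.
Section~\ref{sec:III} is devoted to Theorem~\ref{thm:III}, and Section~\ref{sec:discussion} to the
hypotheses and to open problems. No proof relies on a computer.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symbols and their \texorpdfstring{$N$}{N}-soliton conditions}
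A \emph{symbol} is a nonzero even holomorphic germ $P$ at $0\in\C^s$ with $P(0)=0$. It acts on sums of
exponentials by $P(D)e^{p\cdot t}\cdot e^{q\cdot t}=P(p-q)e^{(p+q)\cdot t}$. Put
\begin{equation}\label{eq:SN}
S_N[P](p_1,\dots,p_N):=\sum_{\sg\in\{\pm1\}^N}P\Bigl(\sum_i\sg_ip_i\Bigr)\prod_{i<j}\sg_i\sg_jP(\sg_ip_i-\sg_jp_j),
\quad A(p,r):=-\frac{P(p-r)}{P(p+r)} .
\end{equation}
Let $p_1,\dots,p_N$ be zeros of $P$ with $P(p_i\pm p_j)\ne0$, and write $A_{ij}:=A(p_i,p_j)$. Hirota's
function $\sum_{I}\prod_{i<j\in I}A_{ij}\prod_{i\in I}e^{p_i\cdot t+\delta_i}$, where $I$ runs over the
subsets of $\{1,\dots,N\}$, solves the equation for all $\delta_i$ exactly when the sums \eqref{eq:SN}
vanish for all subfamilies of the $p_i$ \cite{Hirota1980,Hirota2004}. The sums $S_1$ and $S_2$ always
vanish on zeros of $P$.

\begin{definition}
Let $Z$ be the germ of the zero set of $P$. Its irreducible components are the \emph{branches} of $P$,
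and a branch is \emph{curved} if it is not a hyperplane. The symbol satisfies the \emph{$N$SC on}
$V\subseteq Z$ if $S_N[P]$ vanishes on $V^N$.
\end{definition}

We work with small representatives in which the smooth part of each branch is connected. On a curved
branch $V$ the tangent hyperplane $T_p$ is not constant. The maps $(p,r)\mapsto p\pm r$ are therefore
submersions at general points of $V\times V$, and $A$ is a nonzero meromorphic function there. The 3SC
on $V$ is equivalent to
\begin{equation}\label{eq:3SC}
\begin{aligned}
A_{12}\bigl[A_{13}A_{23}P(p_1+p_2+p_3)&+P(p_1+p_2-p_3)\bigr]\\
&+A_{13}P(p_1-p_2+p_3)+A_{23}P(-p_1+p_2+p_3)=0 .
\end{aligned}
\end{equation}
We shall also write $S_3[P]=\sum_\sg W[P](\sg_1p_1,\sg_2p_2,\sg_3p_3)$, where
\[
W[g](p_1,p_2,p_3):=g(p_1+p_2+p_3)\,g(p_1-p_2)\,g(p_1-p_3)\,g(p_2-p_3).
\]

A \emph{Gaussian} is a function $ce^{B}$ with $c\ne0$ and $B$ a quadratic form. As observed in
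\cite[Appendix~A]{ShiI}, one has $S_N[e^BP]=e^{N\sum_iB(p_i)}S_N[P]$. We call two symbols
\emph{equivalent} if they differ by a Gaussian factor and an invertible linear substitution; they then
satisfy the same conditions. The number of \emph{essential variables} of $P$ is the least $n$ such
that $P$ is equivalent to a function of $n$ coordinates.

We denote by $P^{(d)}$ the homogeneous part of degree $d$ of $P$, put $Q:=P^{(2)}$, and write $P_x$
for the derivative along a constant vector $x$. The polar form of a quadratic form is denoted by the
same letter, so that $Q(x,x)=Q(x)$, and $\rad Q$ is its radical.

\begin{lemma}\label{lem:additive}
Let $V$ be an irreducible hypersurface germ at $0$ other than a hyperplane, and let $f$ be holomorphic
near $0$. If $f(p-r)=f(p)-f(r)$ for $p,r\in V$, then $f$ is linear.
\end{lemma}

\begin{proof}
Differentiation in $p$ at $p=r$ shows that $f$ and its linear part $\ell$ have the same differential
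along $V$. Hence $f(p-r)=\ell(p-r)$, and the points $p-r$ fill an open set.
\end{proof}

\subsection{Theta symbols and sigma functions}\label{subsec:theta}
\begin{definition}
A \emph{theta symbol} is a nonzero locally uniform limit on $\C^3$ of functions
$ce^{B(z)}\theta_{a,b}(Lz,\tau)$, where $L\in GL_3(\C)$, the characteristic $(a,b)$ is even and
$\theta_{a,b}(0,\tau)=0$.
\end{definition}

\begin{lemma}\label{lem:extension}
Let $g(z;\lambda)$ be a power series in $z$ whose coefficients are polynomials in $\lambda\in\C^n$.
Suppose that, for $\lambda$ outside an algebraic hypersurface, it represents an entire function of $z$
depending holomorphically on $\lambda$. Then $g$ is entire in $(z,\lambda)$.
\end{lemma}

\begin{proof}
Every $\lambda$ is the centre of a disc whose boundary misses the hypersurface, and the same holds for
small translates of this disc. Cauchy's estimates for the coefficients hold uniformly on these
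boundaries, hence at the centres by the maximum principle.
\end{proof}

Let $\fs_1(\eta;g_2,g_3)=\eta-\frac{g_2}{240}\eta^5-\frac{g_3}{840}\eta^7+\cdots$ be the sigma function of
Weierstrass, and let $\fs_2(\xi,w;\lambda)=\xi-\frac13w^3+\cdots$ be Klein's sigma function of the curve
$y^2=x^5+\lambda_4x^4+\dots+\lambda_0$. We use the following facts \cite{BEL,Nakayashiki2010}. The
Taylor coefficients of both functions are polynomials in the parameters. For a smooth curve each is a
Gaussian times an odd theta function, and $\fs_2$ vanishes on the Abel image
$(\xi,w)=\int_\infty(1,x)\,dx/2y$. By Lemma~\ref{lem:extension} both functions are entire in their
variables and parameters.

Write the zero set of $\fs_2$ near the origin as $\xi=\phi(w)$. Then $\phi'=1/x$ and $\phi''=-2y/x^3$,
so that
\begin{equation}\label{eq:genus2}
(\phi'')^2=R(\phi'),\qquad R(X)=4\bigl(X+\lambda_4X^2+\dots+\lambda_0X^6\bigr).
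\end{equation}
By continuity this holds for every $\lambda$. The product of two odd theta functions of genera two and
one is an even theta function of genus three which vanishes at the origin. Consequently
$\fs_2(\xi,w)\,\fs_1(\eta)$ is a theta symbol for all values of the parameters.

\section{Hirota integrability of theta symbols}\label{sec:I}

\begin{theorem}[Theorem~I]\label{thm:I}
Every theta symbol satisfies the $N$SC on its whole zero set in $\C^3$, for every $N\ge3$.
\end{theorem}

\begin{proof}
By Hurwitz's theorem each zero of a nonzero limit is a limit of zeros, so the conditions pass to
limits. The locus $\theta_{a,b}(0,\tau)=0$ has pure dimension five, whereas products of polarized abelian
varieties have at most four moduli. The other points of this locus are Jacobians of hyperelliptic
curves; see \cite{BirkenhakeLange} for this and for the classical facts used below. We may thus assume
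that $P$ is the theta function of a curve $C:\ y^2=f_7(x)$, $\deg f_7=7$, with divisor
$\Theta=u(C)+u(C)$. Here $u$ is the Abel map based at $\infty$, and $u(\bar a)=-u(a)$ for the
hyperelliptic involution $a\mapsto\bar a$. By Riemann's theorem the pull-back of $\mathcal O(\Theta)$
under $a\mapsto u(a)+e$ has degree three, and the zeros $b_1,b_2,b_3$ of any nonzero section satisfy
$\sum_ku(b_k)=-e$.

Let $\nu$ be the derivative of $P$ in the direction tangent to $u(C)$ at $u(\infty)$. It is odd, and on
$\Theta$ it is a nonzero section of $\mathcal O(\Theta)$. In
\[
G(p_1,\dots,p_N):=\frac{P(p_1+\dots+p_N)}{\prod_{i<j}P(p_i+p_j)}\prod_i\nu(p_i)^{N-2}
\]
the factors of automorphy cancel, so $G$ is a meromorphic function on $\Theta^N$. By \eqref{eq:SN},
\begin{equation}\label{eq:SG}
S_N=\frac{\prod_{i<j}P(p_i+p_j)P(p_i-p_j)}{\prod_i\nu(p_i)^{N-2}}\,
\sum_\sg\sg_1\cdots\sg_N\,G(\sg_1p_1,\dots,\sg_Np_N).
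\end{equation}
Put $p_i=u(a_{2i-1})+u(a_{2i})$ with $a_j=(x_j,y_j)$. We claim that
\begin{equation}\label{eq:det}
G=\mathrm{const}\cdot\frac{\det\bigl(1,x_j,\dots,x_j^{N+1},\,y_j,\,x_jy_j,\dots,x_j^{N-3}y_j\bigr)_{1\le j\le2N}}
{\prod_{j<k}(x_j-x_k)} .
\end{equation}

Regard both sides as functions of $a_1$, the other points being general. Then $P(\sum_ip_i)$ vanishes
on the unique effective divisor $\mathfrak b$ with
$\mathfrak b+\sum_{j\ge2}a_j\sim(2N+2)\infty$, and $P(p_1+p_i)$ vanishes at
$\bar a_2,\bar a_{2i-1},\bar a_{2i}$. The section $\nu(p_1)$ vanishes at $\bar a_2$, where $p_1=0$, and at
$\infty$; its third zero is then $\infty$ again. Hence $G$ has the divisor
$\mathfrak b-\sum_{j\ge2}\bar a_j+(2N-4)\infty$. The entries of the determinant form a basis of the
functions with a pole of order at most $2N+2$ at $\infty$, so the determinant has the divisor
$\mathfrak b+\sum_{j\ge2}a_j-(2N+2)\infty$. The denominator has the divisor
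$\sum_{j\ge2}(a_j+\bar a_j)-(4N-2)\infty$. The quotient of the two sides of \eqref{eq:det} is therefore
independent of $a_1$, and likewise of every $a_j$.

A change of the sign of $p_i$ changes the signs of $y_{2i-1}$ and $y_{2i}$ and nothing else. Each term
of the determinant contains only $N-2$ of the $y_j$. It is therefore independent of at least one
$\sg_i$ and is annihilated by the sum in \eqref{eq:SG}.
\end{proof}

\begin{remark}
Formula \eqref{eq:det} is a variant of the determinant formulas of Fay \cite[p.~33]{Fay1973} and
\^Onishi \cite{Onishi2005}. The last step is the counterpart for theta functions of the parity argument
which proves Theorem~I of \cite{ShiI}.
\end{remark}

\section{Colliding momenta}\label{sec:collisions}

In this section $P$ is a squarefree symbol which satisfies the 3SC on a curved branch $V$. For a
general point $p\in V$ let $H\neq0$ be the restriction of the Hessian of $P$ at $p$ to $T_p$. Let $m$ be
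the order of $P$ at the origin, and put $k=1$ if $2V\subseteq Z$ and $k=0$ otherwise. For polynomials,
Shi \cite{ShiII} obtained restrictions on $m$ by letting three momenta collide along an arc. Collisions
in independent directions give a restriction on the curvature as well.

\begin{lemma}[Triple collisions]\label{lem:triple}
Suppose that $m>2k$. Then $m=2k+2$, the function $\alpha:=P^{(m)}|_{T_p}/H^k$ is a nonzero quadratic form,
and
\begin{equation}\label{eq:minimal}
\alpha(x)H(y)+\alpha(y)H(x)=2\,\alpha(x,y)H(x,y)\qquad(x,y\in T_p).
\end{equation}
Consequently $\rank\alpha\le2$. If $\alpha=\xi\eta$ with independent linear forms, then $H$ is a linear
combination of $\xi^2$ and $\eta^2$. If $\alpha=\xi^2$, then $H$ vanishes on $\ker\xi$.
\end{lemma}

\begin{proof}
The form $P^{(m)}$ vanishes on finitely many hyperplanes only, so $\alpha$ is a nonzero rational function,
homogeneous of even degree $e:=m-2k\ge2$. Write $V$ near $p$ as a graph over $T_p$, let $p_i$ be the point
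above $\eps x_i$, and put $x_{ij}:=x_i-x_j$. To leading order in $\eps$,
\[
P(p_1+p_2-p_3)\sim\eps^2H(x_{13},x_{23}),\quad P(p_i-p_j)\sim\eps^mP^{(m)}(x_{ij}),\quad
P(p_i+p_j)\sim c\,\eps^{2k}H(x_{ij})^k
\]
with $c\ne0$. For $k=1$ the last formula holds because $P(2z)/P(z)$ is a unit near $p$. Thus
$A_{ij}\sim-\eps^e\alpha(x_{ij})/c$. The first term of \eqref{eq:3SC} is $O(\eps^{3e})$, and $3e>e+2$. With
$x=x_{12}$ and $y=x_{23}$, the coefficient of $\eps^{e+2}$ gives
\[
\alpha(x)H(x+y,y)-\alpha(x+y)H(x,y)+\alpha(y)H(x,x+y)=0 .
\]
For $y=x$ this is $(4-2^e)\alpha(x)H(x)=0$, so $e=2$. The part of degree two in $y$ is
$\alpha(x)H(y)-d\alpha_x(y)H(x,y)+\alpha(y)H(x)=0$. It shows that $\alpha(y)$ is a quadratic form, and it is
then \eqref{eq:minimal}.

If $\alpha(x)=0$, then $H(x)\,\alpha(\cdot)=2\alpha(x,\cdot)H(x,\cdot)$. If $\rank\alpha\ge3$, this forces
$H(x)=0$ for all such $x$. Then $H$ is a multiple of $\alpha$, and \eqref{eq:minimal} gives
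$\alpha(x)\alpha(y)=\alpha(x,y)^2$, a contradiction. If $\alpha=\xi\eta$, it gives $H(x,y)=0$ for
$x\in\ker\xi$ and $y\in\ker\eta$, which is the assertion. If $\alpha=\xi^2$, it gives $H(x)=0$ on $\ker\xi$.
\end{proof}

\begin{lemma}[Double collisions]\label{lem:double}
Suppose that $2V\not\subseteq Z$. For general $p,r\in V$ there is a number $\kappa(p,r)$ such that
\begin{equation}\label{eq:key}
P_{xx}(r)+P_x(r)\,\partial_x\log A(p,r)=\kappa(p,r)\,Q(x)\qquad(x\in T_p),
\end{equation}
where $\partial_x$ acts on $p$.
\end{lemma}

\begin{proof}
Let $p(\eps)$ be a curve in $V$ through $p$ with velocity $x$. In \eqref{eq:3SC} take $p_1=p(\eps/2)$,
$p_2=p(-\eps/2)$ and $p_3=r$. Then $p_1-p_2=\eps x+O(\eps^3)$ and $A_{12}=-\eps^2Q(x)/P(2p)+O(\eps^3)$, while
the bracket has a limit which does not depend on $x$. The last two terms add up to $\eps^2A(p,r)$ times the
left-hand side of \eqref{eq:key}, up to $O(\eps^3)$.
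\end{proof}

\begin{lemma}[Inessential directions]\label{lem:inessential}
Suppose that $2V\not\subseteq Z$. If a nonzero vector $x\in\rad Q$ is tangent to $V$ on an open subset, then
$P$ has fewer than $s$ essential variables.
\end{lemma}

\begin{proof}
The function $P_x$ vanishes on $V$. Hence the odd meromorphic function $f:=P_x/P$ is holomorphic at a general
point $r\in V$, and $P_{xy}(r)=f(r)P_y(r)$ for every vector $y$. Polarize \eqref{eq:key} in $x$ and a vector
$y\in T_p\setminus T_r$. This gives $\partial_x\log A(p,r)=-2f(r)$, that is, $f(p+r)-f(p-r)=2f(r)$.
Interchanging $p$ and $r$ and subtracting, we obtain
\[
f(p-r)=f(p)-f(r).
\]
Differentiation along $x$ in $p$ and in $r$ gives $f_x(p-r)=f_x(p)=f_x(r)$, so $f_x$ is constant. A pole of
$f$ would lie on a branch on which $P_x\not\equiv0$, and there $f_x=P_{xx}/P-P_x^2/P^2$ would have a double
pole. Thus $f$ is holomorphic, and it is linear by Lemma~\ref{lem:additive}. If $B$ is a quadratic form with
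$B_x=f$, then $e^{-B}P$ is constant along $x$.
\end{proof}

We shall refer to the following situation as hypothesis
\begin{itemize}
\item[(H)] $P$ is a squarefree symbol on $\C^s$ with $s\ge3$ essential variables, and it satisfies the 3SC on
a curved branch $V$ with $2V\not\subseteq Z$.
\end{itemize}
Under (H) we have $Q\ne0$, the conclusions of Lemma~\ref{lem:triple} hold with $\alpha=Q|_{T_p}$, and no nonzero
vector of $\rad Q$ is tangent to $V$ on an open subset.

\section{Quadratic parts of rank at least three}\label{sec:rank3}

\subsection{The linearized condition and cones}
On null vectors of a quadratic form $Q$ one has $\sg_i\sg_jQ(\sg_ip_i-\sg_jp_j)=-2Q(p_i,p_j)$ and
$\sum_\sg Q(\sum_i\sg_ip_i)=0$. Hence $Q$ satisfies every $N$SC, and the 3SC for $Qe^{\eps h}$ reads, to first
order in $\eps$,
\begin{equation}\label{eq:linearized}
\sum_{\sg\in\{\pm1\}^3}Q\Bigl(\sum_i\sg_ip_i\Bigr)\Bigl[h\Bigl(\sum_i\sg_ip_i\Bigr)+\sum_{i<j}h(\sg_ip_i-\sg_jp_j)\Bigr]=0
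\qquad\bigl(Q(p_i)=0\bigr).
\end{equation}

\begin{lemma}\label{lem:unit}
Let $\rank Q\ge3$. A form $h$ of even degree $d\ge4$ which satisfies \eqref{eq:linearized} is zero.
\end{lemma}

\begin{proof}
For null vectors $p,q$ put $\Delta(p,q):=h(p+q)-h(p-q)$. At $(p,p,q)$ the identity gives
$\Delta(2p,q)=2\Delta(p,q)$. Since $\Delta$ is symmetric, $2^d\Delta(p,q)=\Delta(2p,2q)=4\Delta(p,q)$, and so
$\Delta=0$. This means that $h(z)=h(z')$ whenever $Q(z,z')=0$ and $Q(z)+Q(z')=0$. Two general points of the
quadric $Q=1$ are both orthogonal to some $z'$ with $Q(z')=-1$, because $\rank Q\ge3$. Thus $h$ is constant on
this quadric, and $h=cQ^{d/2}$.

As $\Delta=0$, the sum over $i<j$ in \eqref{eq:linearized} is independent of $\sg$ and contributes nothing. For
null vectors with $Q(p_i,p_j)=1$, $i\ne j$, what remains is $c\,(2\cdot6^{n}+6\cdot(-2)^{n})=0$ with
$n=d/2+1$. Hence $c=0$.
\end{proof}

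\begin{proposition}[Cones]\label{prop:cones}
Let $P$ be a squarefree symbol with a curved branch. Suppose that every curved branch $V$ carries the 3SC and
satisfies $2V\subseteq Z$. Then $P$ is a Gaussian times a quadratic form of rank at least three.
\end{proposition}

\begin{proof}
The map $V\mapsto2V$ permutes the finitely many curved branches, so each of them is invariant under a dilation
$2^{-j}$ with $j\ge1$. A line through $0$ and a small point of $V$ then meets $V$ in a sequence tending to $0$.
Thus all branches are cones. The form $P^{(m)}$ therefore vanishes on $Z$, and $P=P^{(m)}e^h$ with $h$ even and
holomorphic.

Suppose that $m\ge4$, and apply Lemma~\ref{lem:triple} to a curved branch, with $k=1$. As the branch is a cone,
$p$ lies in $T_p$ and in the radical of $H$, so $\alpha(p)=0$ by \eqref{eq:minimal}. On the other hand
$P^{(m)}(p+x)=\alpha(p+x)H(x)$ for $x\in T_p$, and the quadratic term of the left-hand side is
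$\frac12e^{-h(p)}H(x)$. Thus $\alpha(p)\ne0$, a contradiction.

Hence $P=Qe^h$, and $\rank Q\ge3$ because $Z$ is not a union of hyperplanes. Remove the part of $h$ of degree
at most two by a Gaussian. If anything remains, its lowest homogeneous part satisfies \eqref{eq:linearized},
which contradicts Lemma~\ref{lem:unit}.
\end{proof}

\subsection{The symbols attached to binary octics}
\begin{lemma}\label{lem:three}
If \textup{(H)} holds and $\rank Q\ge3$, then $s=\rank Q=3$.
\end{lemma}

\begin{proof}
Since $Q$ is irreducible, $V=Z$, and \eqref{eq:minimal} holds at all smooth points of $Z$. A general null vector
$p$ of $Q$ is a limit of zeros of the functions $\eps^{-2}P(\eps z)$, which tend to $Q$. In the limit
\eqref{eq:minimal} becomes $Q(x)Q(y)=Q(x,y)^2$ on the orthogonal complement of $p$. There $Q$ has rank
$\rank Q-2$, so $\rank Q=3$. At a general point of $V$ the form $Q|_{T_p}$ has rank at most two, which forces
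$\rad Q\subseteq T_p$. Hence $\rad Q=0$.
\end{proof}

For the rest of this section let $s=3$ and $Q=z_1^2+z_2^2+z_3^2$. The conic $Q=0$ is parametrized by
$n(x):=(1-x^2,\ \ii(1+x^2),\ 2x)$. Condition \eqref{eq:minimal} is now the equation of minimal surfaces,
\begin{equation}\label{eq:M}
M[P]:=Q(\nabla P)\,\nabla^2P-\Hess P(\nabla P,\nabla P)=0\quad\text{on }Z .
\end{equation}
Indeed, $M[P]$ is the difference of the two sides of \eqref{eq:minimal} for tangent vectors with
$x\times y=\nabla P$.

\begin{proposition}\label{prop:octic}
For each quartic form $F$ there is exactly one symbol $\fs_F=Q+F+\cdots$ which satisfies the 3SC on its zero
set. It is entire in $(z,F)$ and it is a theta symbol. If $f_8(x):=3F(n(x))$ has eight distinct roots, then
$\fs_F$ is a Gaussian times the theta function of the curve $C:\ y^2=f_8(x)$ with divisor $C-C$, in the
coordinates $\int n(x)\,dx/y$.
\end{proposition}

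\begin{proof}
\emph{Step 1: a recursion.} Let $P=Q+P^{(4)}+\cdots$ satisfy the 3SC on $Z$. Then \eqref{eq:M} holds. If
$2Z\ne Z$, this is Lemma~\ref{lem:triple}. Otherwise $Z$ is the cone $Q=0$, and it suffices to note that
$M[Q]=16Q$ and that \eqref{eq:M} depends only on $Z$.

Divide $M[P]$ by $P$, and $S_3[P]$ by $P(p_1)$, $P(p_2)$ and $P(p_3)$, by repeatedly replacing $z_1^2$ with
$z_1^2-P(z)$. The remainders have degree at most one in the first coordinate of each argument, and they vanish
on $Z$ and on $Z^3$ respectively, so they are zero. Give the coefficients of $P^{(j)}$ the weight $j-2$. The
part of degree $d$ of the first remainder and the part of degree $d+6$ of the second are polynomials of weight
$d-2$ in these coefficients. Their vanishing is therefore a system
\[
\mathcal L_d\bigl(P^{(d)}\bigr)=\mathcal N_d\bigl(P^{(4)},\dots,P^{(d-2)}\bigr)
\]
with a linear map $\mathcal L_d$ and a polynomial map $\mathcal N_d$ which do not depend on $P$.

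We show that $\mathcal L_d$ is injective for even $d\ge6$. If $\mathcal L_d(R)=0$, then both remainders vanish
for $Q+\eps R$ modulo $\eps^2$. By Euler's identity,
\[
M[Q+\eps R]\equiv16(Q+\eps R)+4\eps\bigl[Q\,\nabla^2R-(d-1)(d-4)R\bigr]\pmod{\eps^2}.
\]
Hence $R=Qh$ with $h$ of degree $d-2\ge4$. The vanishing of the second remainder then gives
\eqref{eq:linearized}, and $h=0$ by Lemma~\ref{lem:unit}.

Fix left inverses of the maps $\mathcal L_d$. They define recursively a formal series $\fs_F=Q+F+\cdots$ whose
coefficients are polynomials in $F$, and every $P$ as above equals $\fs_F$ with $F=P^{(4)}$.

\emph{Step 2: general $F$.} Suppose that $f_8$ has eight distinct roots, let $\gamma(x)=\int n(x)\,dx/y$ be the
Abel map of $C$, and let $P$ be the even theta function with divisor $C-C$. It has order two at the origin by
Riemann's singularity theorem. Expand the identity $P(\gamma(x+\eps)-\gamma(x-\eps))=0$. The coefficient of
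$\eps^2$ shows that $P^{(2)}$ vanishes on the conic, so we may normalize $P^{(2)}=Q$. The coefficient of $\eps^4$
is $\frac43Q(\gamma',\gamma''')+16P^{(4)}(\gamma')$, and $Q(\gamma',\gamma''')=-Q(\gamma'')=-4/y^2$. Therefore
\[
3P^{(4)}(n(x))=y^2=3F(n(x)).
\]
So $F-P^{(4)}=QB$ for a quadratic form $B$, and $e^BP=Q+F+\cdots$. This function satisfies the 3SC by
Theorem~\ref{thm:I}, hence equals $\fs_F$ by Step~1.

\emph{Step 3: all $F$.} The function constructed in Step~2 depends holomorphically on $F$, because the periods
of $C$ do so locally. By Lemma~\ref{lem:extension}, $\fs_F$ is entire in $(z,F)$. It is thus a theta symbol for
every $F$, and it satisfies the 3SC by Theorem~\ref{thm:I}.
\end{proof}

By uniqueness, the equivalence class of $\fs_F$ depends only on the eight roots of $f_8$ on the projective line,
up to projective transformations. Table~\ref{tab:classical} locates the classical equations. Its last column is
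obtained by restricting the quartic part of the symbol to the conic defined by the quadratic part.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\hline
equation & symbol & multiplicities of the roots\\
\hline
KP & $z_1^4-4z_1z_3+3z_2^2$ & $8$\\
BKP & $z_1^6-5z_1^3z_2-5z_2^2+9z_1z_3$ & $7,1$\\
Hirota--Satsuma--Ito & $z_1^3z_2-3z_1^2-z_2z_3$ & $5,3$\\
two-dimensional Toda & $z_1z_2-4\sinh^2(z_3/2)$ & $4,4$\\
Hirota & $\sum_{j=1}^3c_j\cosh z_j$ & $2,2,2,2$\\
Miwa & $\sum_{j=1}^4c_j\cosh z_j$,\quad $z_4=z_1+z_2+z_3$ & $2,2,2,1,1$\\
equation \eqref{eq:master} & $\theta_{a,b}(z,\tau)$ & $1,1,1,1,1,1,1,1$\\
\hline
\end{tabular}
\medskip
\caption{Members of the family $\fs_F$. The coefficients are general subject to $\sum_jc_j=0$, and $\tau$ is
general subject to $\theta_{a,b}(0,\tau)=0$.}
\label{tab:classical}
\end{table}

\section{Quadratic parts of rank at most two and the classification}\label{sec:rank2}

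\subsection{Rank one}
\begin{proposition}\label{prop:rank1}
Under \textup{(H)} the form $Q$ does not have rank one.
\end{proposition}

\begin{proof}
Suppose that $Q=\xi^2$. By Lemma~\ref{lem:triple}, $H$ vanishes on $L_p:=T_p\cap\ker\xi$. Near a general point
the level sets of $\xi$ on $V$ are therefore affine, and $V$ has a parametrization
$p=\gamma(\xi)+\sum_{j=1}^{s-2}t_jx_j(\xi)$, where the $x_j(\xi)$ form a basis of $L_p$. Since
$\rad Q=\ker\xi$, none of the functions $P_{x_j(\xi)}$ vanishes identically on $V$; in particular $L_p$ is not
constant.

By \eqref{eq:key}, $\partial_{t_j}\log A(p,r)=-P_{x_jx_j}(r)/P_{x_j}(r)$, whence $\partial_{t_j}^2\log A=0$. Near
a general point of the diagonal of $V\times V$ the function $A$ is holomorphic and has the same divisor as
$P(p-r)$. Each component of this divisor is tangent to $\partial_{t_j}$, for otherwise $\partial_{t_j}^2\log A$
would have a double pole along it. By symmetry the same is true in the variable $r$. The divisor thus comes from
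a curve in the plane $(\xi(p),\xi(r))$ which contains the diagonal. Near a general point of the diagonal it
follows that $P(p-r)$ is a unit times a power of $\xi(p-r)$, and the exponent is two because $Q=\xi^2$.

The differences $p-r$ with $\xi(p)=\xi(r)$ fill an open subset of $\ker\xi$, since $L_p$ is a nonconstant
hyperplane of that space. Hence $\xi$ divides $P$, and for the same reason it divides $P/\xi$. This is impossible
for squarefree $P$.
\end{proof}

\subsection{Rank two}
\begin{proposition}\label{prop:rank2}
If \textup{(H)} holds and $\rank Q=2$, then $s=3$ and $P$ is equivalent to
$\fs_2(\xi,w;\lambda)\,\fs_1(\eta;g_2,g_3)$ for some values of the parameters.
\end{proposition}

\begin{proof}
\emph{Step 1: $V$ is a cylinder.} Write $Q=\xi\eta$. A general tangent hyperplane does not contain $\rad Q$. So
there are linear coordinates $\xi,\eta,w,v_1,\dots,v_{s-3}$ in which $V$ is, near a general point, a graph
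$w=F(\xi,\eta,v)$. By Lemma~\ref{lem:triple} all second derivatives of $F$ other than $F_{\xi\xi}$ and
$F_{\eta\eta}$ vanish. Thus $F=F_1(\xi)+F_2(\eta)+\sum_jc_jv_j$. The vectors $\partial_{v_j}+c_j\partial_w$ would
lie in $\rad Q$ and be tangent to $V$, so $s=3$. As $V$ is curved, we may assume $F_1''\not\equiv0$.

Apply \eqref{eq:key} to the null vector $x=\partial_\xi+F_1'(\xi)\partial_w$. For general $r$ it shows that
$\partial_\xi\log A(p,r)$ depends on $p$ only through $\xi(p)$. Near $p=r$ the holomorphic function $A(\cdot,r)$
is therefore a product of a function of $\xi$ and a function of $\eta$. Its leading term is a multiple of
$\xi(p-r)\eta(p-r)$, so $P(p-r)=0$ whenever $\eta(p)=\eta(r)$. These differences fill an open subset of the plane
$\eta=0$, and hence $\eta$ divides $P$. If $F_2''\not\equiv0$, then $\xi$ would divide $P$ too, and $P$ would have
no curved branch. So $F_2$ is affine, and after a linear change of $w$ it is constant. Since $P/\eta=\xi+\cdots$
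is odd and defines $V$, we obtain
\[
P=\eta\,\bigl(\xi-\phi(w)\bigr)e^{h},
\]
where $\phi=O(w^3)$ is odd and nonzero and $h$ is even. Let $C$ be the plane curve $c(t)=(\phi(t),t)$. We write
points of $V$ as $p=(c,\eta)$ and $r=(c',\eta')$, with $c=c(t)$ and $c'=c(t')$. Then \eqref{eq:key} gives
\begin{equation}\label{eq:keyC}
\partial_t\log A(p,r)=-P_{xx}(r)/P_x(r),\qquad x=\phi'(t)\,\partial_\xi+\partial_w .
\end{equation}

\emph{Step 2: separation of variables.} The right-hand side of \eqref{eq:keyC} does not involve $\eta$. Hence
$\partial_t[h_\eta(p-r)-h_\eta(p+r)]=0$. Applying $\partial_\eta+\partial_{\eta'}$, we see that
$h_{\eta\eta}(p+r)$ is independent of $t$, and by symmetry of $t'$. Thus $h=h_0(\xi,w)+\eta f(\xi,w)+h_1(\eta)$
with $f$ odd. The difference $f(c+c')-f(c-c')$ is independent of $t$, so it equals its value $2f(c')$ at $t=0$.
Interchanging $c$ and $c'$ gives $f(c-c')=f(c)-f(c')$, and $f$ is linear by Lemma~\ref{lem:additive}. After removing
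a Gaussian we have $P=\vartheta(\xi,w)\,g(\eta)$ with odd functions $\vartheta=\xi+\cdots$ and $g=\eta+\cdots$.

\emph{Step 3: the curve.} Put $X=\phi'(t)$ and $Y=\phi''(t)$, and let $X'$, $Y'$ be their values at $t'$. We have
$\vartheta_x(c')=\vartheta_\xi(c')(X-X')$. The function $\vartheta_{xx}(c')$ is a quadratic polynomial in $X$, and
differentiating $\vartheta(c(t))=0$ twice shows that its value at $X=X'$ is $-\vartheta_\xi(c')Y'$. So
\eqref{eq:keyC} takes the form
\[
\partial_t\log A=\frac{Y'}{X-X'}+\beta_0(t')+\beta_1(t')X .
\]
Near a general value of $t$ write $Y^2=R(X)$ with $R$ holomorphic; then $dY/dt=R_X(X)/2$. The mixed derivative
$\partial_t\partial_{t'}\log A$ is symmetric in $t,t'$. It follows that
\[
E[R]:=\frac{R_X(X)+R_X(X')}{2(X-X')}-\frac{R(X)-R(X')}{(X-X')^2}
\]
is the sum of a function which is affine in $X$ and a function which is affine in $X'$. Hence
$\partial_X^2\partial_{X'}^2E[R]=0$. The operator $E$ commutes with translations, and
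$E[X^n]=\sum_{j=0}^{n-2}(\frac n2-1-j)X^{n-2-j}X'^{\,j}$. For $n\ge7$ the term $j=2$ survives the differentiation.
Therefore $R$ is a polynomial of degree at most six, and $(\phi'')^2=R(\phi')$ holds identically.

If $\phi$ has order $n\ge3$ and $R$ has order $j$ at $0$, then $2(n-2)=j(n-1)$. This forces $j=1$ and $n=3$.
After rescaling $\xi$ and $P$, the polynomial $R$ has the form in \eqref{eq:genus2} for some $\lambda$. The equation
$\phi'''=R_X(\phi')/2$ with zero initial data determines $\phi$, so $C$ is the zero set of $\fs_2(\cdot\,;\lambda)$.

\emph{Step 4: the factor $\vartheta$.} The 3SC reads
\begin{equation}\label{eq:product}
\sum_\sg W[\vartheta](\sg_1c_1,\sg_2c_2,\sg_3c_3)\,W[g](\sg_1\eta_1,\sg_2\eta_2,\sg_3\eta_3)=0\qquad(c_i\in C).
\end{equation}
Put $\eta_1=\eta_2$. The terms with $\sg_1=\sg_2$ vanish, and $W[g](\eta_1,-\eta_1,\eta_3)$ is a nonzero odd function
of $\eta_3$. Hence $W[\vartheta]$ is even in $c_3$ and, being alternating, in each $c_i$. The same argument applies
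to $\fs_2$, because $\fs_2\fs_1$ satisfies the 3SC by Theorem~\ref{thm:I}.

Write $\vartheta=\fs_2e^{\mu}$ with $\mu$ even. Then $\mu(c_1+c_2+c_3)+\mu(c_1-c_3)+\mu(c_2-c_3)$ is even in $c_3$.
This says that the odd function $f(z):=\mu(z+c_3)-\mu(z-c_3)$ satisfies $f(c_1+c_2)=f(c_1)+f(c_2)$. Since $C=-C$,
Lemma~\ref{lem:additive} shows that $f$ is linear. The Hessian of $\mu$ is thus invariant under translation by
$2c_3$ for all small $c_3\in C$. Sums of two such vectors fill an open set, so the Hessian is constant, and we may
assume $\vartheta=\fs_2$.

\emph{Step 5: the factor $g$.} Now \eqref{eq:product} reduces to
$\sum_\sg W[g](\sg_1\eta_1,\sg_2\eta_2,\sg_3\eta_3)=0$, an equation which every $\fs_1$ satisfies. By the choice of a
Gaussian and of $g_2,g_3$ we arrange that $g$ and $\fs_1$ agree up to degree seven. Suppose that
$g/\fs_1=1+c\eta^d+\cdots$ with $c\ne0$ and $d\ge8$ even. The lowest term of the equation gives
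\[
\sum_\sg W[\eta](\sg_1\eta_1,\sg_2\eta_2,\sg_3\eta_3)\Bigl[\Bigl(\sum_i\sg_i\eta_i\Bigr)^d+\sum_{i<j}(\sg_i\eta_i-\sg_j\eta_j)^d\Bigr]=0 .
\]
At $(1,2,3)$ the values of $W[\eta]$ for $\sg=(+,+,+),(+,+,-),(+,-,+),(+,-,-)$ are $-12,0,60,-48$, and the sum is
\[
-24\,\bigl(6^d-5\cdot5^d+8\cdot4^d-3^d-9\cdot2^d+6\bigr).
\]
The bracket equals $241920$ for $d=8$. It is positive for $d\ge10$, where $6^d>5^{d+1}$ and
$8\cdot4^d>3^d+9\cdot2^d$. This contradiction shows that $g=\fs_1$.
\end{proof}

\subsection{The classification}
\begin{theorem}[Theorem~II]\label{thm:II}
Let $P$ be a squarefree symbol with at least three essential variables and at least one curved branch. The
following are equivalent:
\begin{enumerate}
\item[(a)] $P$ satisfies the 3SC on each of its curved branches;
\item[(b)] $P$ extends to an entire function which satisfies the $N$SC on its whole zero set for every $N\ge3$;
\item[(c)] $P$ is equivalent to a quadratic form, or to one of the theta symbols
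\[
\fs_F(z_1,z_2,z_3),\qquad \fs_2(z_1,z_2;\lambda)\,\fs_1(z_3;g_2,g_3).
\]
\end{enumerate}
In particular, if $P$ has at least four essential variables and satisfies \textup{(a)}, then it is a Gaussian times
a quadratic form.
\end{theorem}

\begin{proof}
We may assume that all $s$ variables are essential. Suppose that (a) holds. If $2V\subseteq Z$ for every curved
branch $V$, then Proposition~\ref{prop:cones} gives (c). Otherwise (H) holds for some branch, and $Q\ne0$. Rank one
is excluded by Proposition~\ref{prop:rank1}, rank two is Proposition~\ref{prop:rank2}, and higher rank is covered by
Lemma~\ref{lem:three} and Proposition~\ref{prop:octic}. The implication (c)$\Rightarrow$(b) follows from
Theorem~\ref{thm:I} and from the computation for quadratic forms at the beginning of Section~\ref{sec:rank3}.
Finally, (b) contains (a).
\end{proof}

\begin{remark}\label{rem:one-branch}
Condition (a) involves no triple of momenta on different branches, whereas (b) includes all mixed families. A single
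branch often suffices. Let $P$ be any symbol with at least three essential variables which satisfies the 3SC on a
curved branch $V$ of multiplicity one with $2V\not\subseteq Z$. The proof of Lemma~\ref{lem:triple} with $k=0$ uses
only the multiplicity of $V$ and gives $m=2$. Then $P$ is squarefree, (H) holds, and (b) and (c) follow.
\end{remark}

\section{Differential--difference equations}\label{sec:III}

Let $\Lambda$ be a finitely generated additive group of linear forms on $\C^s$, and let $\mathcal R$ be the ring of
finite sums $\sum_{\lambda\in\Lambda}P_\lambda(z)e^{\lambda(z)}$ with polynomial coefficients. Every bilinear equation
with constant coefficients and finitely many derivatives and shifts has its symbol in such a ring. The group $\Lambda$
need not be discrete.

\begin{theorem}[Theorem~III]\label{thm:III}
Let $P$ be an even irreducible element of $\mathcal R$ with $P(0)=0$. If $P$ satisfies the 3SC on its zero set in
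$\C^s$, then it satisfies the $N$SC there for every $N\ge3$.
\end{theorem}

For $\Lambda=0$ this is \cite[Theorem~1.2]{ShiIII}. We lift $P$ to an algebraic group, where Theorem~\ref{thm:II}
settles every dimension except two. In dimension two we adapt to algebraic groups the method of
\cite{ShiI,ShiII,ShiIII}, from which we take the fusion of momenta, the use of resonant triples and the count of zeros.

\subsection{Reduction to groups of dimension two}
The ring $\mathcal R$ is the coordinate ring of $G=\C^s\times\operatorname{Hom}(\Lambda,\C^*)$. We write this group
additively; it contains $\C^s$ as a Zariski dense subgroup. Let $Y\subset G$ be the irreducible hypersurface $P=0$. If
$P$ is a polynomial, we take $\Lambda=0$.

The zeros of $P$ in $\C^s$ are Zariski dense in $Y$. This is clear for a polynomial. Otherwise let $K\in\mathcal R$
vanish at these zeros. Their multiplicities are bounded, since the derivatives of $P$ span a space of finite dimension.
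So $K^n/P$ is entire for some $n$. By the theorem of Berenstein and Dostal \cite{BerensteinDostal1974}, an entire
quotient of exponential polynomials is an exponential polynomial divided by a polynomial. Thus $qK^n=PE$ with a
polynomial $q\ne0$ and an exponential polynomial $E$. Sorting the frequencies by cosets of $\Lambda$ shows that
$E\in\mathcal R$. An even divisor of $q$ is a polynomial, so $P$ divides $K$.

It follows that the 3SC holds on $Y$, and it suffices to prove the $N$SC on $Y$. Let $\Gamma:=\{o\in G:\ Y+o=Y\}$. For
$o\in\Gamma$ the function $P(\cdot+o)$ is a unit times $P$ and has the same frequencies as $P$. It is therefore a
constant multiple of $P$, and by evenness
\begin{equation}\label{eq:period}
P(\cdot+o)=\pm P\qquad(o\in\Gamma).
\end{equation}
In particular $P$ descends to the quotient of $G$ by the identity component of $\Gamma$. We may thus assume that
$G=\C^a\times(\C^*)^b$ and that $\Gamma$ is finite.

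The germ $P\circ\exp$ on the Lie algebra of $G$ is a squarefree symbol, and it has $\dim G$ essential variables because
$\Gamma$ is finite. All its branches are curved. Indeed, otherwise $Y$ would be the closure of a subgroup, hence smooth,
whereas $dP(0)=0$. In particular $\dim G\ge2$. If $\dim G\ge3$, then Theorem~\ref{thm:II} gives the $N$SC near the
origin, and so on all of $Y$.

Let now $\dim G=2$. A cone in the plane is a union of lines, so the first paragraph of the proof of
Proposition~\ref{prop:cones} shows that $P(2p)\not\equiv0$ on $Y$. By Lemma~\ref{lem:triple}, $Q\neq0$. Since the
tangent direction of $Y$ is not constant, a general point $a\in Y$ has the following properties:
\begin{equation}\label{eq:general}
P(2a)\neq0,\qquad\text{and $r\mapsto P(r-a)$ has a zero of order two on $Y$ at $r=a$.}
\end{equation}

\subsection{Resonant triples}
A \emph{resonant family} is an irreducible curve of triples $(a,b,c)\in Y^3$ with $a+b+c=0$ on which none of $a,b,c$
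is constant.

\begin{lemma}\label{lem:resonant}
The function $P(a-b)$ does not vanish identically on a resonant family.
\end{lemma}

\begin{proof}
Take a general triple of the family. We first show that, if one of the three differences lies outside $Y$, then all of
them do. If $P(a-b)\ne0$, say, then $S_3(a,b,r)=0$ becomes the symmetric identity
\begin{equation}\label{eq:triangle}
P(r+a)P(r+b)P(r+c)=-P(r-a)P(r-b)P(r-c)\qquad(r\in Y).
\end{equation}
We compare the orders at $r=a$, using \eqref{eq:general}. Since $da+db+dc=0$, the tangent directions of $Y$ at $a,b,c$
are either distinct or all equal. If they are distinct, the left-hand side has order two, so $P(a-b)P(a-c)\ne0$. The
same argument at $r=b$ gives $P(b-c)\ne0$.

Suppose that they are equal. Choose linear coordinates $(u,v)$ on the Lie algebra and take the common slope $x=dv/du$
as the parameter of the family. The nonzero values $\rho_a,\rho_b,\rho_c$ of $du/dx$ add up to zero. At the point $-c$
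the curves $Y+b$ and $Y$ are tangent, and their values of $du/dx$ are $\rho_a$ and $-\rho_c$, which are different. So
$P(r+b)$ has order exactly two at $r=a$, and so has $P(r+c)$. If $P(a-b)$ vanishes on the family, then $P(r-b)$ has order
at least two at $r=a$: either $a-b$ moves in the common tangent direction, or it is a constant in $\Gamma$, where $dP=0$.
The same applies to $a-c$. By \eqref{eq:triangle}, exactly one of $a-b$ and $a-c$ lies on $Y$, and similarly at $b$ and at
$c$. This counts each difference on $Y$ twice and gives a total of three, which is impossible.

Now assume that $a-b\in Y$ on the family. By what has been shown, $a+2b=b-c\in Y$. This point is not constant, for
otherwise it would lie in $\Gamma$, and $2b=(a+2b)-a$ would lie on $Y$. Hence $(a+b,\,b,\,-a-2b)$ is again a resonant
family, and its first difference $a$ lies on $Y$. By induction $a+nb\in Y$ for all $n\ge0$. Choose a triple for which $b$
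has infinite order. The points $a+nb$ are then dense in $Y$, so $b\in\Gamma$. This contradicts the finiteness of $\Gamma$.
\end{proof}

\subsection{The count}
\begin{proof}[Proof of Theorem~\ref{thm:III}]
It remains to treat $\dim G=2$. Let $N\ge4$ and assume the conditions with fewer momenta. Fix general points
$q_1,\dots,q_{N-1}\in Y$. On the normalization $X$ of $Y$ consider the function $\Phi(p):=S_N(p,q_1,\dots,q_{N-1})$ and the
$2(N-1)$ functions $P(p\pm q_i)$.

\emph{Poles.} Let $t$ be a local parameter at one of the points $e$ which are added to $X$ in its smooth completion. The
translates of $P$ span a space $\mathcal W$ of finite dimension, and $P(p(t)+\cdot)=t^{-m_e}(R_e+O(t))$ with
$0\ne R_e\in\mathcal W$. The function $R_e$ does not vanish on $Y$. Otherwise it would be divisible by $P$. Its frequencies
are among those of $P$ and its polynomial degree is no larger, so it would be a constant multiple of $P$. But the orbit of
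$[P]$ in $\mathbb P(\mathcal W)$ is locally closed and isomorphic to $G/\Gamma$, while $p(t)$ leaves every compact subset of
$G$. Hence each function $P(p\pm q_i)$ has exactly $\delta:=\sum_em_e$ zeros on $X$. Every term of $\Phi$ is a constant times
a product of $N$ translates of $P$. If $\Phi\ne0$, it therefore has at most $N\delta$ zeros on $X$.

\emph{Zeros over $\Gamma$.} By \eqref{eq:period} it suffices to consider a point of $X$ over $0$. If $p$ vanishes there to
order $\mu$, then so does each $P(p\pm q_i)$. As a power series in $p$, the function $\Phi$ begins in degree $N-1$ with
$2\prod_i\bigl(-dP_{q_i}(p)\bigr)\,S_{N-1}(q_1,\dots,q_{N-1})$, which is zero. So $\Phi$ has order at least $N\mu$. Let
$\delta_0$ be the sum of the numbers $\mu$ over all points of $X$ above $\Gamma$.

\emph{The other zeros.} By symmetry it suffices to consider a zero $p\notin\Gamma$ of $g:=P(p+q_1)$. Put $w:=p+q_1$. Since
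the $q_j$ are general, $P(p\pm q_j)\ne0$ for $j\ge2$. We show that $P(p-q_1)\ne0$ and that $g$ divides $\Phi$ locally.

If $w\in\Gamma$, then $g$ has order two and $P(p-q_1)=\pm P(2q_1)\ne0$. By \eqref{eq:SN}, $S_N(q_1,q_1,q_2,\dots)$ is a
multiple of $S_{N-2}(q_2,\dots)=0$. Being symmetric, $S_N$ vanishes to second order on this diagonal. It changes at most its
sign when an argument is negated or translated by $\Gamma$. Hence $g$ divides $\Phi$.

If $w\notin\Gamma$, then neither $p$ nor $w$ stays constant when $q_1$ varies. So $(p,q_1,-w)$ is a general triple of a
resonant family, and $P(p-q_1)\ne0$ by Lemma~\ref{lem:resonant}. Moreover $P(w\pm q_j)\neq0$ for $j\ge2$. Modulo $g$, the
condition $S_3(p,q_1,q_j)=0$ now says that
\[
P(p-\rho q_j)P(q_1-\rho q_j)\equiv K_j\,\rho\,P(w-\rho q_j)\quad(\rho=\pm1),\qquad
K_j:=\frac{P(p-q_j)P(q_1-q_j)}{P(w-q_j)} .
\]
The terms of $\Phi$ in which $p$ and $q_1$ have opposite signs contain $g$. Inserting these congruences into the other terms
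gives
\[
\Phi\equiv P(p-q_1)\prod_{j\ge2}K_j\cdot S_{N-1}(w,q_2,\dots,q_{N-1})\pmod g .
\]
The regular function $S_{N-1}(\cdot,q_2,\dots,q_{N-1})$ on $G$ vanishes on $Y$, so it is divisible by $P$. Since $P(w)=g$,
again $g$ divides $\Phi$.

\emph{Conclusion.} Away from $\Gamma$ the zeros of the $2(N-1)$ functions are disjoint, and $\delta>\delta_0$ because
$P(p+q_1)$ vanishes at $p=-q_1$. So $\Phi$ has at least
\[
N\delta_0+2(N-1)(\delta-\delta_0)=N\delta+(N-2)(\delta-\delta_0)>N\delta
\]
zeros. Therefore $\Phi=0$, and $S_N$ vanishes on $Y^N$.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection*{One equation behind the lists}
Within the hypotheses of Theorem~\ref{thm:II}, a search for equations with three-soliton solutions in three or more
variables can only return linearizable equations and forms or limits of \eqref{eq:master}, whatever orders, stencils or
kernels it allows. The three polynomials of \cite[Theorem~1.4]{ShiIII} are the first three rows of
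Table~\ref{tab:classical}. The equations $L(D_x^3+\Lambda)f\cdot f=0$ of \cite{ShiI} come from $\fs_2\fs_1$ with all
parameters equal to zero. The proof of Theorem~\ref{thm:III} extends this description to the irreducible equations in two
variables whose group $G$ has dimension at least three, such as the intermediate long wave equation. Their symbols are
linear pull-backs of those in Theorem~\ref{thm:II}.

The vanishing of an even theta constant of genus three has appeared before in the dispersionless theory. Cl\'ery and
Ferapontov \cite{CleryFerapontov} showed that it is the generic integrable equation of the form $F(\Hess w)=0$ in three
variables. If one substitutes $f=e^w$ into \eqref{eq:master} and keeps only the second derivatives of $w$, one obtains their
equation $\theta_{a,b}(0,\tau+4\pi\ii\Hess w)=0$.

\subsection*{The hypotheses of Theorem~\ref{thm:II}}
Squarefreeness cannot be omitted. For $n\ge1$ the symbols $z_3(z_1^3+z_2)^{2n+1}$ have three essential variables and satisfy
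the 3SC, but not the 4SC, on their curved branch \cite{ShiI}. The existence of a curved branch cannot be omitted either, since
$z_1z_2z_3z_4$ satisfies the 3SC but not the 4SC on its zero set \cite{GursesPekcan2025}.

\subsection*{Open problems}
(1) Analytic symbols in two variables which are not irreducible exponential polynomials. For a plane curve the condition
\eqref{eq:minimal} is empty, and we do not know whether the 3SC implies the higher conditions for all squarefree germs with a
curved branch.
(2) Entire symbols whose curved components all avoid the origin, and single branches with $2V\subseteq Z$. These cases are not
reached by Theorem~\ref{thm:II} or Remark~\ref{rem:one-branch}. Together with (1) they are what remains of the analytic version
of the conjecture in \cite{ShiI}.
(3) A Lax pair for \eqref{eq:master}, and its real regular solutions.

\end{document}
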